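# Hyperlinear groups with the Haagerup property are matricial field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group with the Haagerup property has strongly convergent approximate finite-dimensional representations if and only if it is hyperlinear. This contains the Haagerup–Thorbjørnsen theorem that free groups are MF and the Tikuisis–White–Winter theorem that amenable groups are MF, and the proof uses no random matrices. We also prove, for exact groups, Hayes's conjecture that the MF property is preserved by amalgamation over amenable subgroups.

## 1. Introduction

Groups are countable and discrete, traces are tracial states, and homomorphisms of C\*-algebras are \*-homomorphisms.

A group $G$ is *matricial field* (MF) if there are maps $u_n:G\to U(d_n)$ such that
$$\|u_n(gh)-u_n(g)u_n(h)\|\to0,\qquad \operatorname{tr}u_n(g)\to\delta_{g,e},\qquad \Big\|\sum c_gu_n(g)\Big\|\to\Big\|\sum c_g\lambda(g)\Big\|$$
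for all $g,h\in G$ and all finitely supported $(c_g)$. Here $\lambda$ is the regular representation. The last condition is called strong convergence.

A trace $\tau$ on a separable unital C\*-algebra $A$ is *MF* if there is a unital homomorphism $A\to\prod M_{d_n}/\bigoplus M_{d_n}$ along which the normalized traces converge to $\tau$. It is *hyperlinear* if it is induced by a homomorphism into the ultrapower $\mathcal R^\omega$ of the hyperfinite II₁ factor. A group is MF, respectively hyperlinear, exactly when the canonical trace on $C_r^*(G)$ is [S3].

MF implies hyperlinear. We address two problems.

1. When does the converse hold? See [Sh] for this question about traces.
2. Hayes's conjecture [S3, Conjecture 1.2]: if $G_1,G_2$ are MF and $H$ is a common amenable subgroup, then $G_1*_HG_2$ is MF.

### Previous results

The main classes of groups known to be MF are:

- free groups [HT] and amenable groups [TWW];
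- amenable-by-free groups [RS];
- limit groups [LM] and virtually special groups [MaT];
- graph products of exact residually finite MF groups, and doubles of MF groups over separable subgroups [GKMP];
- certain semidirect and wreath products, and special families of free-by-cyclic groups [GKM].

Hayes's conjecture is known when $H$ is trivial [Ha], when both $G_i$ are amenable and $H$ is normal in both [S3], and for doubles $G*_HG$ [GJKPR, Corollary 8.8].

For traces, faithful *amenable* traces on separable exact C\*-algebras satisfying the universal coefficient theorem (UCT) are quasidiagonal, hence MF [TWW, Ga2, S1]. This does not apply to $C_r^*(G)$ unless $G$ is amenable. Shulman [Sh] treats algebras homotopy dominated by nuclear ones. In the negative direction, non-hyperlinear groups have recently been constructed using property (T) [ALT].

### New results

**Theorem A.** *A group $G$ with the Haagerup property is MF if and only if it is hyperlinear.*

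*More generally, let such a group act on a separable unital nuclear C\*-algebra $D$, and suppose that $D\rtimes_rG$ satisfies the UCT. Then every faithful hyperlinear trace on $D\rtimes_rG$ is MF.*

The UCT holds whenever $D$ is commutative, by Tu [Tu, Theorem 9.3 and Proposition 10.7]. So the first statement is the case $D=\mathbb C$. Exactness of $G$ is not assumed.

**Theorem B.** *Let $G_1,G_2$ be MF groups with a common amenable subgroup $H$. If $G_1$ and $G_2$ are exact, or if $H\cong\mathbb Z$, then $G_1*_HG_2$ is MF.*

**Corollary C.** *The following groups are MF:*

1. *all countable subgroups of $GL_2(k)$, for any field $k$;*
2. *all discrete subgroups of finite products of the groups $SO(n,1)$ and $SU(n,1)$;*
3. *all groups with a free normal subgroup and amenable quotient;*
4. *all amalgamated free products of two amenable groups.*

*For each non-amenable group $G$ in this list, $\operatorname{Ext}(C_r^*(G))$ is not a group.*

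*Proof.* The groups in (1)–(3) have the Haagerup property, by [GHW] for (1) and [CCJJV] for (2) and (3). Linear groups are locally residually finite, and the groups in (3) are sofic [ES]. So all these groups are hyperlinear and Theorem A applies. Item (4) follows from Theorem B and [TWW]. The last assertion holds for every non-amenable MF group, by an observation of Voiculescu; see [HT] and [GKMP, §1.1]. ∎

To my knowledge, each of the four statements is new. They cover the irreducible lattices $SL_2(\mathbb Z[1/p])$ and $SL_2(\mathbb Z[\sqrt2])$, all complex hyperbolic lattices, and all free-by-cyclic groups. For free groups, Theorem A gives a proof of the MF property without random matrices; Magee's survey [Ma, §2.2] notes that the known proofs all rely on them.

We obtain approximate representations, not genuine ones. We do not settle Hayes's conjecture for non-exact factors and general $H$.

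### Method

The key idea comes from Manuilov and Thomsen [MT]. To study an extension of $C_r^*(G)$, they tensor a lift with a deformation that trades the trivial representation for tempered ones. Fell absorption keeps the deformation on the reduced algebra, and they obtain an asymptotic splitting *after adding another extension*.

We apply this to the trace-kernel extension from Schafhauser's proof [S1] of the Tikuisis–White–Winter theorem. That extension absorbs weakly nuclear split extensions. So if the added extension can be made weakly nuclear, it disappears, and an approximate splitting gives matrix models.

The deformation in [MT] is constructed only for certain amalgams. Our main new ingredient, in Section 3, is a substitute that exists for every group with the Haagerup property.

## 2. The trace-kernel extension

Let $\mathcal Q_\omega$ be the norm ultrapower of the universal UHF algebra $\mathcal Q$. There is an exact sequence
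$$0\to J\to\mathcal Q_\omega\xrightarrow{\ q\ }\mathcal R^\omega\to0$$
in which $q$ preserves the trace [KR].

For a C\*-algebra $I$, write $x\mapsto\dot x$ for the quotient map $M(I)\to M(I)/I$. An *extension* is a homomorphism $\beta:A\to M(I)/I$. It is *split* if it lifts to a homomorphism. It is *approximately split* if it has a pointwise bounded sequence of lifts $A\to M(I)$ that is asymptotically linear, multiplicative and \*-preserving in the point-norm sense.

A homomorphism $\nu:A\to M(I)$ is *weakly nuclear* if $x^*\nu(\cdot)x$ is nuclear for every $x\in I$. We abbreviate "contractive completely positive" to ccp.

If $I$ is stable, the Hilbert modules $I\oplus I$ and $I\otimes\mathcal H$, for a nonzero separable Hilbert space $\mathcal H$, are isomorphic to $I$. We use this without comment. Extensions are *equivalent* if they are conjugate by a unitary of Hilbert modules.

We use three known facts.

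**(T1)** [KR, §4] For every separable C\*-subalgebra $C\subset\mathcal Q_\omega$ there is a positive contraction $e\in J\cap C'$ such that $ex=x$ for all $x\in C\cap J$.

**(T2)** [S1, §§3–4] Every separable subset of $\mathcal Q_\omega$ lies in a separable unital C\*-subalgebra $E$ with the following properties, where $I=E\cap J$:

- $I$ is nonzero and stable, and has the corona factorization property;
- $K_0(I)$ is divisible and $K_1(I)=0$;
- $E/I$ is simple and $K_1(E/I)=0$.

We call such an $E$ *good*.

To extract (T2) from [S1], recall what is proved there: $J$ is an "admissible kernel", this property is separably inheritable, and separable admissible kernels are stable, have the corona factorization property and have the stated K-theory. Simplicity and vanishing of $K_1$ are also separably inheritable, and hold for $\mathcal R^\omega$. Choose increasing separable subalgebras with
$$E_n\cap J\subset I_n\subset E_{n+1}\cap J,\qquad q(E_n)\subset R_n\subset q(E_{n+1}),$$
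where $I_n\ne0$ is admissible and $R_n$ is simple with $K_1(R_n)=0$. Then take $E=\overline{\bigcup E_n}$.

**(T3)** (Elliott–Kucerovsky [EK], Kucerovsky–Ng [KN], Gabe [Ga1].) Let $A$ be separable, and let $I$ be separable and stable with the corona factorization property. Suppose that the unital extension of $\beta:A\to M(I)/I$ to the forced unitization $A^+$ sends nonzero elements to full elements. Then $\beta\oplus\dot\nu$ is equivalent to $\beta$ for every weakly nuclear homomorphism $\nu:A\to M(I)$. No nuclearity is required of $\beta$.

Now let $A$ be separable and unital, with a faithful hyperlinear trace $\tau$. Embedding into a corner gives a homomorphism
$$\varphi:A\to\mathcal R^\omega,\qquad \operatorname{tr}\circ\varphi=\tau/2.$$
Fix any such $\varphi$. If $E$ is good and $\varphi(A)\subset q(E)=E/I$, let $\beta$ be the composition of $\varphi$ with the Busby map $E/I\to M(I)/I$.

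The algebra $E$ is the pullback of $M(I)$ and $E/I$ over $M(I)/I$. Hence every lift $\psi:A\to M(I)$ of $\beta$ determines a lift $\hat\psi=(\psi,\varphi):A\to E$ of $\varphi$. If $\psi$ is a homomorphism, so is $\hat\psi$.

**Lemma 2.1.** *Let $\nu:A\to M(I)$ be a weakly nuclear homomorphism. Then $\beta\oplus\dot\nu$ is equivalent to $\beta$. If $\beta\oplus\dot\nu$ is approximately split, then $\tau$ is MF.*

*Proof.* Since $\tau$ is faithful and $\varphi(1)\neq1$, the map $A^+\to E/I$ is injective. The algebra $E/I$ is simple and the Busby map is unital. So (T3) applies.

Under the second hypothesis, $\beta$ is therefore approximately split, say by $(\psi_n)$. The maps $\hat\psi_n$ define a homomorphism $A\to\ell^\infty(\mathcal Q_\omega)/c_0(\mathcal Q_\omega)$, and $\operatorname{tr}\circ\hat\psi_n=\tau/2$.

Let $A_0$ be a countable dense $\mathbb Q[i]$-\*-subalgebra of $A$. Consider finitely many algebraic relations, upper norm bounds and trace values on $A_0$. We can realize them approximately in a matrix algebra: choose $n$ large, then a suitable coordinate of the ultrapower, then a large matrix subalgebra of $\mathcal Q$. A diagonal argument gives a homomorphism $\Theta:A\to\prod M_{d_n}/\bigoplus M_{d_n}$ whose traces converge to $\tau/2$. Lift $\Theta(1)$ to a sequence of projections and pass to the corresponding corners. The normalized traces then converge to $\tau$. ∎

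**Lemma 2.2.** *If $A$ satisfies the UCT, then $E$ can be chosen so that $\beta\oplus\dot\sigma$ is split for some homomorphism $\sigma:A\to M(I)$.*

*Proof.* We first find a ccp lift of $\varphi$, by an argument of Kirchberg. Choose a separable $C\subset\mathcal Q_\omega$ with $q(C)=\varphi(A)$, and take $e$ from (T1). The map $x\mapsto(1-e)x$ is ccp on $C$ and vanishes on $C\cap J$. So it induces a ccp lift $A\to\mathcal Q_\omega$ of $\varphi$. Let $E$ be a good algebra containing the range of this lift.

Then $\beta$ is semisplit, and defines a class in $\operatorname{Ext}^{-1}(A,I)=KK^1(A,I)$ [Bl, §17.6]. Both groups $K_j(I)$ are divisible, so the Ext terms in the UCT vanish. The class is thus determined by the boundary maps $K_0(A)\to K_1(I)$ and $K_1(A)\to K_0(I)$. The first vanishes because $K_1(I)=0$. The second factors through $K_1(E/I)=0$. Hence $[\beta]=0$, which is the assertion. ∎

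The homomorphism $\sigma$ need not be weakly nuclear. In the next two sections we replace it by one that is.

## 3. From the trivial to the regular representation in small steps

**Proposition 3.1.** *Let $G$ have the Haagerup property. Let $T\subset G$ be finite and symmetric with $e\in T$, and let $0<\delta<1$. There are $N\ge1$, unitary representations $\pi_0,\dots,\pi_N$ on $\mathcal H=\ell^2(G)\otimes\ell^2$, and finite-dimensional subspaces $V_0\subset\dots\subset V_N$ such that:*

1. *$\pi_0$ is trivial, $\pi_N=\lambda\otimes1$, and $\dim V_0=1$;*
2. *$\pi_{k+1}(t)V_k\subset V_{k+1}$ for $t\in T$ and $k<N$;*
3. *$\|(\pi_{k+1}(t)-\pi_k(t))|_{V_k}\|\le\delta$ for $t\in T$ and $k<N$.*

The representations will come from powers of a mixing action with an almost invariant set. The region explored in $n$ steps has exponential complexity, while its overlaps with distant translates are superexponentially small. This lets us steer into a set on which all orbit pieces are finite.

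*Proof.* **Step 1: a mixing action.** We construct a measure-preserving action on a standard $\sigma$-finite space $(Z,m)$ and a set $Z_0$ with $m(Z_0)=1$ such that
$$\Phi(g):=m(gZ_0\cap Z_0)\ \text{ belongs to }c_0(G),\qquad \|1_{tZ_0}-1_{Z_0}\|_2\le\delta/3\quad(t\in T).$$
Actions of this kind are known to characterize the Haagerup property [DJZ].

Let $b$ be a proper cocycle for an orthogonal representation $\rho$ on a separable real Hilbert space. The Gaussian construction gives a probability-preserving action on a space $(Y,P)$ and a linear map $v\mapsto\hat v$ to centered Gaussian variables of variance $\|v\|^2$, with $\widehat{\rho(g)v}(y)=\hat v(g^{-1}y)$. After discarding an invariant null set, the formula
$$g(y,r)=\big(gy,\ r+\widehat{b(g)}(gy)\big)$$
defines an action on $Z=Y\times\mathbb R$. For $\ell>0$ put $m=P\times\ell^{-1}\mathrm{Leb}$ and $Z_0=Y\times[0,\ell]$. Then
$$\Phi(g)=\mathbb E\big(1-|\widehat{b(g)}|/\ell\big)_+ .$$
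This tends to $0$ as $\|b(g)\|\to\infty$, and for fixed $g$ it tends to $1$ as $\ell\to\infty$. So a large $\ell$ works.

**Step 2: the bad set is very small.** Let $G$ act diagonally on $(Z^k,m^k)$, where $Z^0$ is a point of mass one. Define
$$\Omega_0=Z^0,\qquad\Omega_{k+1}=T(\Omega_k\times Z_0).$$
Fix $n\geq1$ and put $\Omega=T\Omega_n$. Then $\Omega$ is a union of at most $|T|^{n+1}$ boxes $g_1Z_0\times\dots\times g_nZ_0$ with all $g_i\in T^{n+1}$.

Give $G$ the graph structure with edges $\{g,gt\}$, $t\in T$. For $y\in\Omega$, let $\Lambda(y)$ be the connected component of $e$ in $\{g:g^{-1}y\in\Omega\}$. Left translations are graph automorphisms, so
$$\Lambda(ty)=t\Lambda(y)\qquad\text{if }t\in T\text{ and }y,ty\in\Omega.\tag{3.1}$$
Let $X$ be the measurable set of those $y\in\Omega$ for which $\Lambda(y)$ is infinite.

Write $|\cdot|$ for word length in $\langle T\rangle$, and put
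$$\eta_n=\sup\{\Phi(h):h\in\langle T\rangle,\ |h|>n\},$$
with $\sup\emptyset=0$. Then $\eta_n\to0$.

If $y\in X$, then $\Lambda(y)$ contains some $g$ with $|g|=3(n+1)$, and $y\in\Omega\cap g\Omega$. For such a $g$, a box of $\Omega$ meets the $g$-translate of another box in measure
$$\prod_{i=1}^n\Phi(g_i^{-1}gg_i')\le\eta_n^n,$$
because $|g_i^{-1}gg_i'|\ge n+1$. Summing over $g$ and over pairs of boxes gives
$$m^n(X)\le|T|^{5(n+1)}\eta_n^n.$$
Put $\alpha=\delta^2/18$. Since $\eta_n\to0$, we can fix $n$ so large that
$$(|T|/\alpha)^n\,m^n(X)<1.\tag{3.2}$$

**Step 3: avoiding the bad set.** Put $X_n=X$. For $k=n-1,\dots,0$ define
$$X_k=\big\{y\in Z^k:\ m\{z\in Z_0:(y,z)\in TX_{k+1}\}>\alpha\big\}.$$
Markov's inequality gives $m^k(X_k)\le(|T|/\alpha)\,m^{k+1}(X_{k+1})$. By (3.2), $X_0$ has measure less than one, so it is empty.

For $k<n$ and $y\in Z^k\setminus X_k$, let $\xi_y\in L^2(Z)$ be the normalized indicator function of $\{z\in Z_0:(y,z)\notin TX_{k+1}\}$. For $y\in X_k$, let $\xi_y=1_{Z_0}$. In both cases
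$$\|\xi_y-1_{Z_0}\|^2\le2-2\sqrt{1-\alpha}\le2\alpha=(\delta/3)^2.$$

For $0\le k\le n$ let $\pi_k$ be the Koopman representation on $\mathcal H_k=L^2(Z^k)$. For $k<n$ define isometries
$$\iota_k:\mathcal H_k\to\mathcal H_{k+1},\qquad(\iota_kv)(y,z)=v(y)\xi_y(z).$$
Each $\iota_k$ is within $\delta/3$ of the map $v\mapsto v\otimes1_{Z_0}$, which intertwines the action of each $t\in T$ up to $\delta/3$. Hence
$$\|\pi_{k+1}(t)\iota_k-\iota_k\pi_k(t)\|\le\delta\qquad(t\in T).\tag{3.3}$$

Put $V_0=\mathcal H_0=\mathbb C$ and $V_{k+1}=\operatorname{span}\pi_{k+1}(T)\iota_kV_k$. We claim that the functions in $V_k$ are supported in $\Omega_k\setminus X_k$. This holds for $k=0$. If it holds for $k$, then $\iota_kV_k$ is supported in $(\Omega_k\times Z_0)\setminus TX_{k+1}$. As $T$ is symmetric, the $T$-translates of this set lie in $\Omega_{k+1}\setminus X_{k+1}$. This proves the claim.

**Step 4: passing to the regular representation.** Put $N=n+1$, $\mathcal H_N=L^2(Z^n;\ell^2G)$ and $\pi_N=\pi_n\otimes\lambda$. Let
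$$\zeta_y=|\Lambda(y)|^{-1/2}1_{\Lambda(y)}\quad\text{for }y\in\Omega\setminus X,$$
and $\zeta_y=\delta_e$ for all other $y$. Define an isometry $\iota_n:\mathcal H_n\to\mathcal H_N$ by $(\iota_nv)(y)=v(y)\zeta_y$.

If $y\in\Omega_n\setminus X$ and $t\in T$, then (3.1) gives $\zeta_{ty}=\lambda(t)\zeta_y$. By the claim in Step 3,
$$\pi_N(t)\iota_nv=\iota_n\pi_n(t)v\qquad(v\in V_n,\ t\in T).\tag{3.4}$$
Put $V_N=\operatorname{span}\pi_N(T)\iota_nV_n$.

Use the isometries to regard every $\mathcal H_k$ as a subspace of $\mathcal H_N$, and extend $\pi_k$ by the trivial representation on its orthogonal complement. By Fell absorption, $(\mathcal H_N,\pi_N)\cong(\mathcal H,\lambda\otimes1)$. Properties (1) and (2) hold by construction, and (3) follows from (3.3) and (3.4). ∎

**Lemma 3.2.** *Let $G$ have the Haagerup property. Let $S\ni e$ be a finite symmetric subset, and let $0<\delta<1$. There are representations $\pi_0,\dots,\pi_N$ on $\mathcal H$, with $N\geq1$, $\pi_0$ trivial and $\pi_N=\lambda\otimes1$, and for $0\le k<N$ there are finite-rank projections $p_k$ and positive contractions $c_k=p_kc_kp_k$, such that:*

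- *$c_0=p_0$ has rank one, and $c_kc_{k-1}=c_{k-1}$ for $k\geq1$;*
- *$\|[c_k,\pi_k(s)]\|\le\delta$ and $\|(\pi_{k+1}(s)-\pi_k(s))p_k\|\le\delta$ for $s\in S$.*

*Proof.* Choose an integer $L\ge1/\delta$ and apply Proposition 3.1 to $T=S^L$. Let $p_k$ be the projection onto $V_k$, and put $c_0=p_0$.

For $k\ge1$ and $0\le j\le L$, let $P_j$ be the projection onto $\operatorname{span}\pi_k(S^j)V_{k-1}$. Put $c_k=L^{-1}\sum_{j=0}^{L-1}P_j$. Since $p_{k-1}\le P_j\le p_k$, only the commutator estimate needs proof.

We have $\pi_k(s)P_j\pi_k(s)^*\le P_{j+1}$, and so $\pi_k(s)c_k\pi_k(s)^*\le c_k+1/L$. The same inequality for $s^{-1}$ gives $c_k\le\pi_k(s)c_k\pi_k(s)^*+1/L$. ∎

## 4. Proof of Theorem A

Let $A=D\rtimes_rG$ be as in Theorem A, with canonical unitaries $u_g$. Let $I$ be separable and stable, and let $\sigma:A\to M(I)$ be a homomorphism.

For a unitary representation $\pi$ on $\mathcal H$, Fell absorption gives a homomorphism $A\to A\otimes_{\min}B(\mathcal H)$ with $xu_g\mapsto xu_g\otimes\pi(g)$ for $x\in D$. Composing with $\sigma\otimes\mathrm{id}$ gives
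$$\sigma_\pi:A\to M(I\otimes\mathbb K(\mathcal H)),\qquad\sigma_\pi(xu_g)=\sigma(xu_g)\otimes\pi(g).$$

**Lemma 4.1.** *The homomorphism $\nu=\sigma_{\lambda\otimes1}$ is weakly nuclear.*

*Proof.* For a finite set $\Sigma\subset G$, let $p_\Sigma$ be the projection onto $\ell^2(\Sigma)$. Put $W=\sum_{h\in \Sigma}u_h\otimes e_{h,h}$, a unitary in $A\otimes M_\Sigma$. Then
$$W^*\big(xu_g\otimes p_\Sigma\lambda(g)p_\Sigma\big)W=\sum_{h,\,gh\in \Sigma}u_{gh}^*xu_{gh}\otimes e_{gh,h}\ \in\ D\otimes M_\Sigma .$$
So for every finite-rank projection $p$ on $\ell^2$, the compression of $\nu$ by $1\otimes p_\Sigma\otimes p$ factors through the nuclear algebra $D\otimes M_\Sigma$. These projections converge strictly to $1$, and point-norm limits of nuclear maps are nuclear. ∎

**Proposition 4.2.** *If $\beta:A\to M(I)/I$ is an extension and $\beta\oplus\dot\sigma$ is split, then $\beta\oplus\dot\nu$ is approximately split.*

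We glue the representations $\sigma_{\pi_k}$ along an approximate unit, in the manner of Voiculescu [V]. Only adjacent steps interact, so the error does not depend on $N$.

*Proof.* Let $\Psi:A\to M_2(M(I))$ be a homomorphism lifting $\beta\oplus\dot\sigma$. Write
$$\Psi(a)=\big(\psi(a)\oplus\sigma(a)\big)+\kappa(a),$$
where $\psi$ is the upper left corner of $\Psi$. Then $\psi$ lifts $\beta$, and $\kappa(a)\in M_2(I)$.

Fix $0<\varepsilon<1$, a finite symmetric set $S\ni e$, and a finite set $\mathcal B$ of elements $xu_s$ with $x\in D$, $\|x\|\le1$ and $s\in S$. We construct a ccp lift $\Psi'$ of $\beta\oplus\dot\nu$ such that
$$\|\Psi'(ab)-\Psi'(a)\Psi'(b)\|\le18\varepsilon\|a\|\qquad(a\in A,\ b\in\mathcal B).\tag{4.1}$$
This suffices, since $A$ is separable and the elements $xu_s$ span a dense subspace.

**Choices.** By polynomial approximation there is $\delta\in(0,\varepsilon)$ such that, for contractions $y$ and $h\ge0$ in any C\*-algebra,
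$$\|[h,y]\|\le2\delta\ \Longrightarrow\ \|[(h-h^2)^{1/2},y]\|\le\varepsilon.$$
Apply Lemma 3.2 to $(S,\delta)$ and put $\sigma_k=\sigma_{\pi_k}$. Thus $\sigma_0=\sigma\otimes1$ and $\sigma_N=\nu$.

From an almost idempotent quasicentral approximate unit of $I$, choose positive contractions $d_0,\dots,d_{N-1}$ with $d_kd_{k-1}=d_{k-1}$ and $\|[d_k,\sigma(b)]\|\le\delta$ for $b\in\mathcal B$. Since $\kappa(b)\in M_2(I)$, we can take $d_0$ so far out that, with $r=0\oplus(d_0-d_0^2)^{1/2}$,
$$\|[1\oplus d_0,\kappa(b)]\|,\quad\|r\kappa(b)\|,\quad\|\kappa(b)r\|\ \le\ \varepsilon\qquad(b\in\mathcal B).\tag{4.2}$$

**A partition of unity.** Put $h_{-1}=0$, $h_k=d_k\otimes c_k$ for $0\le k<N$, and $h_N=1$. Then $h_kh_{k-1}=h_{k-1}$. Let $f_k=(h_k-h_{k-1})^{1/2}$ for $0\le k\le N$. These elements commute and satisfy
$$\sum_k f_k^2=1,\qquad f_kf_l=0\ \ (|k-l|\ge2),\qquad f_kf_{k+1}=r_k:=(h_k-h_k^2)^{1/2}.$$

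Let $b\in\mathcal B$ and $k<N$. We have $\|[h_k,\sigma_k(b)]\|\le2\delta$, and hence $\|[r_k,\sigma_k(b)]\|\le\varepsilon$. Since $S$ is symmetric, the product of $\sigma_{k+1}(b)-\sigma_k(b)$ with $1\otimes p_k$, on either side, has norm at most $\delta$. Both $h_k$ and $r_k$ are supported under $1\otimes p_k$. Therefore
$$\|[h_k,\sigma_{k+1}(b)]\|\le4\delta,$$
$$\|\sigma_k(b)r_k-r_k\sigma_{k+1}(b)\|\le2\varepsilon,\qquad\|\sigma_{k+1}(b)r_k-r_k\sigma_k(b)\|\le2\varepsilon.$$
It follows that $\|[f_k^2,\sigma_k(b)]\|\le6\varepsilon$ for all $k\le N$. For $k=0$ the bound is $2\varepsilon$.

**Gluing.** Work on the Hilbert module $\mathcal E=I\oplus(I\otimes\mathcal H)$. Identify $I\oplus I$ with its summand $I\oplus(I\otimes p_0\mathcal H)$, and extend $\kappa(a)$ by zero. Define
$$\Psi_0=(\psi\oplus\sigma_0)+\kappa,\qquad F_0=1\oplus f_0,$$
$$\Psi_k=0\oplus\sigma_k,\qquad F_k=0\oplus f_k\qquad(1\le k\le N).$$
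Every $\Psi_k$ is a homomorphism. For $k=0$, this is because $\Psi_0$ is the direct sum of $\Psi$ and $\sigma\otimes(1-p_0)$.

The preceding estimates give
$$\|\Psi_k(b)F_kF_l-F_kF_l\Psi_l(b)\|\le6\varepsilon\qquad(b\in\mathcal B),\tag{4.3}$$
and the left side vanishes when $|k-l|\ge2$. Indeed, $\kappa$ contributes only when $(k,l)$ is $(0,0)$, $(0,1)$ or $(1,0)$. In those cases, by (4.2), it adds at most $\varepsilon$ to a bound of $2\varepsilon$.

The column $F=(F_k)_k:\mathcal E\to\mathcal E^{N+1}$ is an isometry. Put $\Pi=\bigoplus_k\Psi_k$ and
$$\Psi'(a)=F^*\Pi(a)F=\sum_{k=0}^NF_k\Psi_k(a)F_k .$$
This map is ccp. By (4.3), the matrix $[\Pi(b),FF^*]$ is tridiagonal with entries of norm at most $6\varepsilon$, so its norm is at most $18\varepsilon$. Now (4.1) follows from
$$\Psi'(ab)-\Psi'(a)\Psi'(b)=F^*\Pi(a)\,[\Pi(b),FF^*]\,F.$$

Finally, $h_k\in I\otimes\mathbb K(\mathcal H)$ for $k<N$. So modulo the compact operators on $\mathcal E$ we have $F_0\equiv1\oplus0$, $F_N\equiv0\oplus1$, and $F_k\equiv0$ for all other $k$. Thus $\Psi'(a)\equiv\psi(a)\oplus\nu(a)$, and $\Psi'$ lifts $\beta\oplus\dot\nu$. ∎

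**Proof of Theorem A.** Let $\tau$ be a faithful hyperlinear trace on $A$. Lemma 2.2 provides $\beta$ and $\sigma$ with $\beta\oplus\dot\sigma$ split. By Proposition 4.2, $\beta\oplus\dot\nu$ is approximately split. By Lemma 4.1, $\nu$ is weakly nuclear. Lemma 2.1 now shows that $\tau$ is MF. ∎

## 5. Proof of Theorem B

Put $G=G_1*_HG_2$, $A=C_r^*(G)$, $A_i=C_r^*(G_i)$ and $C=C^*(H)=C_r^*(H)$. Let $\tau$ denote the canonical traces. We cannot assume the UCT for $A$. Instead we use four further known results.

**(T4)** Any two trace-preserving embeddings of a separable amenable tracial von Neumann algebra into $\mathcal R^\omega$ are unitarily conjugate (Connes). If separable von Neumann subalgebras $N_1,N_2\subset\mathcal R^\omega$ contain a common amenable subalgebra $N_0$, then some unitary $v\in N_0'\cap\mathcal R^\omega$ makes $N_1$ and $vN_2v^*$ free over $N_0$ [Po].

**(T5)** [Hi, Oz, Tu] If $\Gamma$ is exact, there is a compact metrizable $\Gamma$-space $X$ such that $B=C(X)\rtimes_r\Gamma$ is nuclear and satisfies the UCT, and the composition
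$$K_0^{\rm top}(\Gamma)\xrightarrow{\ \mu\ }K_0(C_r^*\Gamma)\xrightarrow{\ \iota_*\ }K_0(B)$$
is bijective. Here $\mu$ is the assembly map and $\iota$ is the inclusion. One takes for $X$ the space of probability measures on an amenable compact metrizable $\Gamma$-space.

**(T6)** [Th] For separable $B$ and separable stable $I$, there is a homomorphism $\chi:B\to M(I)$ such that every element of $KK(B,I)$ is represented by a Cuntz pair $(\chi',\chi)$. That is, $\chi':B\to M(I)$ is a homomorphism with $\dot\chi'=\dot\chi$.

**(T7)** [S2, §4] Two unital homomorphisms from a separable unital nuclear UCT algebra into $\mathcal Q_\omega$ are unitarily equivalent if they induce the same faithful trace and the same map on $K_0$. (Faithfulness of the trace makes them full, as required in [S2].)

**Step 1: free position.** Since $G_i$ is MF, there are unital trace-preserving homomorphisms $\psi_i:A_i\to\mathcal Q_\omega$. Unitaries of $\mathcal R^\omega$ lift to $\mathcal Q_\omega$. So by (T4), after conjugating $\psi_2$, the maps $q\psi_i$ are the restrictions of one trace-preserving embedding of $L(G)=L(G_1)*_{L(H)}L(G_2)$.

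Compose with the corner embedding $\mathcal Q_\omega\to M_2(\mathcal Q_\omega)\cong\mathcal Q_\omega$. We obtain $\varphi:A\to\mathcal R^\omega$ with trace $\tau/2$, and homomorphisms $\psi_i$ that lift $\varphi|_{A_i}$ and satisfy $\psi_1(1)=\psi_2(1)$.

**Step 2: matching K-theory.** We change the lifts so that $\psi_1|_C$ and $\psi_2|_C$ agree on $K_0$. If $H\cong\mathbb Z$, then $K_0(C)=\mathbb Z[1]$ and they already agree. So assume that both $G_i$ are exact.

Take a good $E$ containing the ranges of $\psi_1$ and $\psi_2$. By (T2), the sequence
$$0\to K_0(I)\to K_0(E)\to K_0(E/I)\to0$$
is exact. It has a section $\theta$, because $K_0(I)$ is divisible.

Fix $i$. Take $B\supset A_i$ from (T5) and $\chi$ from (T6). Since $B$ is nuclear, $\chi|_{A_i}$ is weakly nuclear. Let $\psi_i$ act on $I$ by multiplication. By Lemma 2.1 there is a unitary $U:I\oplus I\to I$ such that $U(\psi_i\oplus\chi|_{A_i})U^*$ agrees with $\psi_i$ modulo $I$.

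For each Cuntz pair $(\chi',\chi)$, the homomorphism $U(\psi_i\oplus\chi'|_{A_i})U^*$ then determines a homomorphism $\psi^{\chi'}:A_i\to E$ lifting $\varphi|_{A_i}$. By additivity and unitary invariance of Cuntz pairs,
$$\psi^{\chi'}_*-\psi^{\chi}_*=[\chi',\chi]_*\circ\iota_*:\ K_0(A_i)\to K_0(I)\subset K_0(E).$$
The map $\theta\varphi_*-\psi^\chi_*$ takes values in $K_0(I)$. By the UCT for $B$ and (T6), we can choose $\chi'$ with
$$[\chi',\chi]_*=(\theta\varphi_*-\psi^\chi_*)\circ\mu\circ(\iota_*\mu)^{-1}.$$
Then $\psi^{\chi'}_*=\theta\varphi_*$ on the range of $\mu$.

That range contains the image of $K_0(C)$, because assembly is natural for subgroup inclusions and is surjective for the amenable group $H$ [HK]. Replace $\psi_i$ by $\psi^{\chi'}$, for $i=1,2$. Both restrictions to $C$ now induce $\theta\circ(\varphi|_C)_*$.

**Step 3: matching the lifts.** The algebra $C$ is nuclear and satisfies the UCT [Tu]. The unitizations of $\psi_1|_C$ and $\psi_2|_C$ induce the same faithful trace on $C^+$. So (T7) gives a unitary $w\in\mathcal Q_\omega$ with $w\psi_2(c)w^*=\psi_1(c)$ for $c\in C$.

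We arrange that $q(w)=1$. The unitary $q(w)$ lies in the von Neumann algebra $\varphi(C)'\cap\mathcal R^\omega$, so it equals $\exp(\mathrm ih)$ for a self-adjoint $h$ in that algebra. Take a self-adjoint lift $h_0$ of $h$, and apply (T1) to $C^*(h_0,\psi_2(C))$. Then $h_1=(1-e)h_0$ is a self-adjoint lift of $h$ that commutes with $\psi_2(C)$. Replace $w$ by $w\exp(-\mathrm ih_1)$.

Now $\psi_1$ and $w\psi_2(\cdot)w^*$ agree on $C$ and still lift the restrictions of $\varphi$. They define a unitary representation $\gamma$ of $G$ in a corner of $\mathcal Q_\omega$, with $q\gamma(g)=\varphi(\lambda(g))$. Each restriction $\gamma|_{G_i}$ extends to $C_r^*(G_i)$.

Choose a new good algebra $E$ containing $\gamma(G)$. Let $I$ and $\beta$ be as in Section 2, and let $\gamma$ act on $I$ by multiplication.

**Step 4: the Manuilov–Thomsen deformation.** We use the Julg–Valette path [JV] on the Bass–Serre tree. Its vertex set is $\mathcal V=G/G_1\sqcup G/G_2$. Let $\rho_0$ be the permutation representation on $\ell^2(\mathcal V)$, and fix a vertex $o$.

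For adjacent vertices $x,y$ and $t\in[0,\pi/2]$, let $c_t(x,y)$ be the rotation
$$\delta_y\mapsto\cos t\,\delta_y+\sin t\,\delta_x,\qquad\delta_x\mapsto\cos t\,\delta_x-\sin t\,\delta_y,$$
fixing the other basis vectors. Since $c_t(y,x)=c_t(x,y)^{-1}$, multiplication along geodesics extends $c_t$ to an equivariant cocycle on $\mathcal V\times\mathcal V$. Hence
$$\rho_t(g)=c_t(o,go)\rho_0(g)$$
is a unitary representation. For each $g$, the map $t\mapsto\rho_t(g)$ is norm continuous, and $\rho_t(g)-\rho_0(g)$ has finite rank.

At $t=\pi/2$ the vector $\delta_o$ is fixed. For $x\ne o$, send $\delta_x$ to the oriented edge from $x$ towards $o$, with the convention that reversing an edge changes its sign. This identifies $\rho_{\pi/2}$ with $1\oplus\lambda_{G/H}$.

Let $\Gamma_t:C^*(G)\to M(I)\otimes_{\min}B(\ell^2\mathcal V)$ be the homomorphism defined by $\gamma\otimes\rho_t$. Let $a$ belong to the kernel of $C^*(G)\to A$. We show that $\Gamma_t(a)\in I\otimes\mathbb K$.

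The representation $\gamma\otimes\rho_0$ is the sum of the representations induced from $\gamma|_{G_1}$ and $\gamma|_{G_2}$. By continuity of induction it is weakly contained in $\lambda$, so $\Gamma_0(a)=0$. Consequently
$$\Gamma_t(a)=\Gamma_t(a)-\Gamma_0(a)\in M(I)\otimes\mathbb K.$$
Since $\dot\gamma$ extends to $C_r^*(G)$, Fell absorption shows that the image of $\Gamma_t(a)$ in $(M(I)/I)\otimes\mathbb K$ is zero. Therefore $\Gamma_t(a)\in I\otimes\mathbb K$.

Thus $\Gamma_t$ induces a point-norm continuous path $\beta_t$ of extensions of $A$ by $I\otimes\mathbb K$, and $\beta_0$ is split. By [MT, Theorem 2.1], an extension joined by such a path to a split extension lifts to an asymptotic homomorphism. Hence
$$\beta_{\pi/2}=\beta\oplus\dot\nu,\qquad\text{where }\nu=\gamma\otimes\lambda_{G/H},$$
is approximately split.

The representation $\nu$ is induced from the amenable group $H$, so it extends to $A$. It is also weakly nuclear. Indeed, compress it to a finite set of cosets $g_xH$ and conjugate by $\operatorname{diag}(\gamma(g_x))$. The result takes values in matrices over the nuclear algebra $C^*(\gamma(H))$, and we conclude as in Lemma 4.1.

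By Lemma 2.1, the canonical trace on $A$ is MF. ∎
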